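# An unconditional, nearly optimal Bogomolov bound for abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Galateau proved a lower bound for the essential minimum of a subvariety of an abelian variety A that is optimal up to a power of a logarithm. He assumed that A has a positive density of ordinary primes. We prove such a bound for every abelian variety over $\overline{\mathbb Q}$, in every codimension. The exponent of the logarithm becomes polynomial in the dimension and the codimension. The bound depends polynomially on the Faltings height of A and does not depend on a field of definition.

## 1. Introduction

Let $A$ be an abelian variety of dimension $g$ over $\overline{\mathbb Q}$, with stable Faltings height $h_F(A)$. Let $L$ be a symmetric ample line bundle on $A$. Degrees and the Néron–Tate height $\hat h$ are taken with respect to $L$. For $X\subset A$ closed and $V\subset A$ irreducible, put
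$$X(\varepsilon)=\{x\in X(\overline{\mathbb Q}):\hat h(x)\le\varepsilon\},\qquad \mu(V)=\inf\{\varepsilon: V(\varepsilon)\text{ is Zariski dense in }V\}.$$
A *coset* is a translate of an abelian subvariety. We call $V$ *transverse* if it lies in no coset other than $A$.

### Known results

Ullmo and Zhang proved that $\mu(V)>0$ unless $V$ is a torsion coset. The best quantitative results known to me are the following.

* Let $V\subsetneq A$ be transverse of codimension $k$, and let $\omega_1(V)$ be the least degree of a hypersurface containing $V$. Galateau [Ga1] proved
$$\mu(V)\ge \frac{c(A,L)}{\omega_1(V)}\,(\log 3\deg V)^{-(5g(k+1))^{k+1}}\tag{1}$$
under **Hypothesis H**: $A$ has ordinary reduction at a set of primes of positive density. See also [Ga2] for small codimension. Hypothesis H is known for powers of elliptic curves, abelian surfaces, CM abelian varieties and some other classes. In general it is a case of an open conjecture of Serre.
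* Under Hypothesis H, Checcoli, Veneziano and Viada [CVV] obtained a relative version. If $V$ is transverse of codimension $k$ in a translate of $B$, then $\mu(V)\ge c(A,L,\eta)(\deg B)^{1/k-\eta}(\deg V)^{-1/k-\eta}$.
* Without Hypothesis H, David and Philippon [DP1] proved explicit bounds with a much larger power of $1/\deg V$. The exponent is $2(g+1)^2$ in the simplified form quoted in [Ga1], whereas the optimal exponent is $1/k$.
* Gao, Ge and Kühne [GGK] proved bounds that are uniform in $A$, with no explicit dependence on $\deg V$.

### New results

For $V\subsetneq A$ irreducible, define
$$\omega(V)=\min_{V\subset Z\subsetneq A}\Big(\frac{\deg Z}{\deg A}\Big)^{1/\operatorname{codim}Z},$$
where $Z$ runs over irreducible subvarieties. Thus $\omega(V)\le\omega_1(V)$ and $\omega(V)\le(\deg V)^{1/\operatorname{codim}V}$. Put
$$\Lambda(t)=\max\{2,\ h_F(A),\ \log\deg A,\ \log t\},\qquad \lambda(g,k)=2gk+\tfrac43k(k+1)(k+2).$$
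The constants $c(g)$ and $C(g)$ below are positive, effectively computable, and depend only on $g$.

**Theorem A.** *For every $(A,L)$ and every transverse $V\subsetneq A$ of codimension $k$,*
$$\mu(V)\ \ge\ \frac{c(g)}{\omega(V)\,\Lambda(\omega(V))^{\lambda(g,k)}}.$$

This improves (1) in four ways.

1. Hypothesis H is removed. In particular, $\mu(V)\ge c(A,L,\eta)(\deg V)^{-1/k-\eta}$ on every abelian variety and for every $\eta>0$. This is the effective Bogomolov conjecture as stated in [CVV].
2. The exponent is polynomial in $g$ and $k$. For a curve in a fourfold it is $104$ instead of $40\,960\,000$.
3. The logarithm involves the obstruction index instead of the degree.
4. The dependence on $(A,L)$ is explicit and involves no field of definition.

**Corollary B.** *Let $V\subset A$ be irreducible and not a coset. Let $a+B$ be the smallest coset containing $V$, and let $k=\dim B-\dim V$. Then*
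$$\mu(V)\ge c(g)\Big(\frac{\deg B}{\deg V}\Big)^{1/k}\max\{2,h_F(A),\log\deg B,\log\deg V\}^{-\lambda(g,k)}.$$

**Theorem C.** *Let $L$ be very ample, and let $X\subsetneq A$ be the common zero set of a family of sections of $L^{\delta}$. Put $\theta=\lceil C(g)\,\delta\,\Lambda(\delta)^{\lambda(g,g-1)}\rceil$. Then $X(1/\theta)$ is covered by at most $\theta^g\deg A$ cosets contained in $X$.*

The power of $\omega$ in Theorem A is optimal. Indeed, a component $V_\ell$ of $[\ell]^{-1}V$ satisfies
$$\mu(V_\ell)=\ell^{-2}\mu(V),\qquad \omega(V_\ell)\le\ell^2\omega(V),\tag{2}$$
because $\deg[\ell]^{-1}Z=\ell^{2\operatorname{codim}Z}\deg Z$. I do not remove the factor $\Lambda^{\lambda}$, which is expected to be unnecessary (see [DP2]). In particular, Theorem A does not contain the uniform result of [GGK].

### Method and credits

Following Amoroso and David [AD], Galateau uses that many $p$-torsion points are $p$-adically close to the origin. This is where ordinary reduction enters. We use only that the differential of $[p]$ is divisible by $p$, which holds for every reduction type. The same fact underlies Raynaud's proof of the Manin–Mumford conjecture.

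Let $Z$ have dimension $d$ and trivial stabilizer. Vanishing on $[p]Z$ imposes about $p^{2d}n^d\deg Z$ conditions on sections of $L^n$. The main new step, Proposition 6, shows that being $p$-adically small there imposes only about $p^{d}n^d\deg Z$ conditions. An interpolation determinant at small points is then too divisible by $p$.

The use of a determinant follows Amoroso, as in [Ga1]. The slope formalism is Bost's and was applied to this problem in [Ga2]. Lemma 3(b), the induction in §6 and the form of Theorem C adapt the toric arguments of Amoroso and Viada [AV].

**Conventions.** The letter $C$ denotes effective positive constants that depend only on $g$ and may change from line to line. Replacing $L$ by $L^3$ multiplies $\mu$ by $3$ and divides $\omega$ by $3$. We may therefore assume from now on that **$L$ is very ample**. Closed subsets carry their reduced structure.

## 2. Geometric lemmas

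For an integer $n\ge1$, an *$n$-divisor* is an effective divisor numerically equivalent to $nL$. For $S\subset A$, let $\langle S\rangle_n$ be the intersection of all $n$-divisors containing $S$, or $A$ if there are none. This operation preserves inclusions, is idempotent, and commutes with translations.

A line bundle numerically equivalent to $L$ is a translate of $L$, hence very ample. So if $y\notin\langle S\rangle_n$, some section of $L^{n+1}$ vanishes on $S$ but not at $y$. In particular $\langle S\rangle_{n+1}\subset\langle S\rangle_n$.

An equidimensional closed set $Z$ is *$\delta$-isolated* if each of its irreducible components is a component of $\langle Z\rangle_\delta$.

If $W$ is an intersection of $\delta$-divisors, the degrees of its components sum to at most $\delta^g\deg A$. This follows from Bézout's theorem by cutting with one divisor at a time.

An abelian subvariety $B$ has an orthogonal complement $B^\perp$. Addition $B\times B^\perp\to A$ is an isogeny, and it pulls $L$ back to a bundle numerically equivalent to $L|_B\boxtimes L|_{B^\perp}$. Hence $\hat h(b+a)=\hat h(b)+\hat h(a)$ for $b\in B$ and $a\in B^\perp$. By [GR, §§2.2–2.3],
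$$\deg B^\perp\le C\deg A\deg B,\qquad h_F(B)\le h_F(A)+C\log(2\deg B).\tag{3}$$

**Lemma 1.** *Let $\varphi:A'\to A$ be an isogeny and let $S\subset A$. Suppose that an effective divisor $D'\equiv n\varphi^*L$ contains $\varphi^{-1}(S)$ and misses a point $y$. Then $\varphi(y)\notin\langle S\rangle_n$.*

*Proof.* The map $\varphi^*$ is surjective on $\operatorname{Pic}^0$, so $\mathcal O(D')\cong\varphi^*M$ for some $M$. The finite abelian group $\ker\varphi$ acts on the space of sections of $\varphi^*M$ that vanish on $\varphi^{-1}(S)$. Some eigenvector in this space is nonzero at $y$. Its divisor is invariant, so it equals $\varphi^*D$ for an $n$-divisor $D$. This $D$ contains $S$ and misses $\varphi(y)$. ∎

Part (a) of the next lemma is the usual Philippon–Waldschmidt count. Part (b) is an intrinsic variant of a bound of Chardin and Philippon [CP].

**Lemma 2.** *Let $X\subset A$ be equidimensional, of dimension $d\ge1$ and codimension $k\ge1$.*

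(a) *For integers $N,T\ge1$, the sections of $L^N$ vanishing to order at least $T$ at every point of $X$ form a subspace of codimension at most $(d+1)T^kN^d\deg X$.*

(b) *If $X$ is $\delta$-isolated and $n\ge6g\delta$, the restriction map $H^0(A,L^n)\to H^0(X,L^n)$ has rank at least $n^d\deg X/(2^dd!)$.*

*Proof.* (a) We may assume $X$ irreducible. The degree of a nondegenerate projective variety exceeds its codimension, so $h^0(X,L^N)\le N^d\deg X+d$.

Fix a $k$-dimensional subspace $U\subset\operatorname{Lie}A$ complementary to $T_xX$ for general $x\in X$. Suppose $f$ vanishes to order at least $t$ along $X$. Its Taylor term of order $t$ is then a global section of $L^N|_X\otimes\operatorname{Sym}^t(\operatorname{Lie}A)^\vee$. At a general point $x$, this term is a form on $\operatorname{Lie}A/T_xX$. It therefore vanishes if its restriction to $U$ does. So passing from order $t$ to order $t+1$ costs at most $\binom{t+k-1}{k-1}h^0(X,L^N)$ conditions. Sum over $t<T$.

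(b) Let $W$ be the base locus of the sections of $L^{\delta+1}$ vanishing on $X$. The components of $X$ are components of $W$. General sections $z_0,\dots,z_d$ of $L$ define a finite map $X\to\mathbb P^d$. Its fibre over $(1:0:\dots:0)$ consists of $D=\deg X$ points. At these points the map is étale, and $W$ coincides locally with $X$.

Let $\mathfrak a$ be the ideal sheaf generated by the sections defining $W$ together with $z_1^{\delta+1},\dots,z_d^{\delta+1}$. The $D$ points are isolated zeros of $\mathfrak a$. They are also isolated zeros of the multiplier ideal $\mathcal J=\mathcal J(\mathfrak a^g)$. Indeed, $\mathcal J$ is trivial where $\mathfrak a$ is, and $\mathcal J\subset\mathcal J(\mathfrak m_x^g)=\mathfrak m_x$ at each zero $x$ of $\mathfrak a$.

Put $m=g(\delta+1)+1\le n/2$. Nadel vanishing [La, §9.4] gives $H^1(A,L^m\otimes\mathcal J)=0$. Hence there are $f_1,\dots,f_D\in H^0(A,L^m)$ whose matrix of values at the $D$ points is invertible. This matrix remains invertible on nearby complex fibres.

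Suppose $\sum\Phi_i(z_0,\dots,z_d)f_i=0$ on $X$, with $\Phi_i$ homogeneous of degree $n-m$. Then every $\Phi_i$ vanishes on an open subset of $\mathbb P^d(\mathbb C)$, so it is zero. The rank is therefore at least $D\binom{n-m+d}{d}\ge D(n/2)^d/d!$. ∎

**Lemma 3.** *Let $Z\subsetneq A$ be $\delta$-isolated. Assume that $\operatorname{Stab}Z=\{a:Z+a=Z\}$ acts transitively on the components of $Z$. Then:*

(a) $\deg\operatorname{Stab}Z\le\delta^g\deg A$;

(b) *for every prime $p$, the set $[p]Z$ is $p^{2g-2}\delta$-isolated.*

*Proof.* Put $W=\langle Z\rangle_\delta$. It is invariant under $\operatorname{Stab}Z$. By noetherianity, $W+a\subset W$ implies $W+a=W$.

(a) The identity component of $\operatorname{Stab}W$ preserves each component of $W$, so it preserves $Z$. Thus $\operatorname{Stab}Z$ is a union of components of $\operatorname{Stab}W=\bigcap_{x\in W}(W-x)$. The latter is an intersection of $\delta$-divisors.

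(b) Let $Z_1$ be a component of $Z$, and let $Y'\supsetneq[p]Z_1$ be irreducible and closed. Choose a component $Z'$ of $[p]^{-1}Y'$ containing $Z_1$. Then $Z'\supsetneq Z_1$.

We claim that $Z'\not\subset W+\xi$ for every $\xi\in A[p]$. Otherwise $Z_1-\xi\subset W$, and so $Z-\xi\subset W$ by transitivity. Then $W-\xi=\langle Z-\xi\rangle_\delta\subset W$, so $W+\xi=W$. This gives $Z'\subset W$, although $Z_1$ is a component of $W$.

Choose $y\in Z'$ outside all the sets $W+\xi$. For each $\xi$, choose a $\delta$-divisor containing $Z+\xi$ and missing $y$. The sum of these divisors contains $[p]^{-1}[p]Z$ and has class $p^{2g-2}\delta\,[p]^*L$. By Lemma 1, $Y'\not\subset\langle[p]Z\rangle_{p^{2g-2}\delta}$. ∎

## 3. Integral models and global estimates

Let $K$ be a number field. For a place $w$ above a prime $p$, normalise $|p|_w=1/p$ and put $\nu_w=[K_w:\mathbb Q_p]/[K:\mathbb Q]$. Thus $\sum_{w\mid p}\nu_w=1$. Sums over $w$ run over finite places. We write $\operatorname{av}_\sigma$ for the average over the embeddings $\sigma:K\to\mathbb C$. Arakelov degrees are divided by $[K:\mathbb Q]$.

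We use two published results.

**Moret-Bailly models** ([Bo1, §4.3, Theorem 4.10], and [Bo2, §4.2] for semistability). Fix an integer $n\ge1$ and finitely many points of $A$. There is a number field $K$, containing any prescribed number field, and a smooth semistable commutative group scheme $\mathcal A$ over $\mathcal O_K$ that is a model of $A$. It carries a cubist hermitian line bundle $\mathcal L$ extending $L$, with the following properties.

* The given points extend to sections, and $\widehat{\deg}\,x^*\mathcal L=\hat h(x)$ for $x\in\mathcal A(\mathcal O_K)$.
* The theorem of the cube holds for $\mathcal L$ on $\mathcal A^3$, and the metrics have translation-invariant curvature.
* For $m\in\{1,n\}$, give $E_m=H^0(\mathcal A,\mathcal L^m)$ the $L^2$ norms for the Haar probability measures. Then $E_m$ is a semistable hermitian vector bundle of slope
$$\hat\mu(E_m)=-\tfrac12h_F(A)+\tfrac14\log\big(h^0(A,L^m)/(2\pi)^g\big).$$

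To obtain one model for both values of $m$, include the finite group $K(L^{2n})$ among the given points. Then $(\mathcal A,\mathcal L^n)$ is a Moret-Bailly model of $(A,L^n)$. The normalisation of $h_F$ affects only our constants.

**The matrix lemma** (Masser, Bost, Autissier; in the form [GR, Théorème 1.1]). Let $\rho_\sigma$ be the length of a shortest nonzero period of $A_\sigma$ for the Riemann form of $L$. Then
$$\operatorname{av}_\sigma\rho_\sigma^{-2}\le14\max\{1,h_F(A),\log\deg A\}.$$

Let $u:E_m\to G$ be a generically surjective $\mathcal O_K$-linear map to a hermitian vector bundle of rank $r$. Using local bases, put
$$\iota_w(u)=-\log\max|r\times r\text{ minors of }u|_w\ \ge0.$$
By semistability, $E_m/\ker u$ has degree at least $r\hat\mu(E_m)$. Comparing its determinant with that of $G$ gives
$$\sum_w\nu_w\,\iota_w(u)\le\widehat{\deg}\,G-r\hat\mu(E_m)+r\operatorname{av}_\sigma\log\|u\|_\sigma.\tag{4}$$

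Let $\mathcal I$ be the ideal of the zero section. For $y\in\mathcal A(\mathcal O_K)$ define
$$\beta_w(y)=\iota_w(E_1\to y^*\mathcal L),\qquad\kappa_w=\iota_w(E_1\to\mathcal L/\mathcal I^2\mathcal L).$$
Both maps are generically surjective because $L$ is very ample.

**Lemma 4.** *Put $h=\Lambda(1)$.*

(a) *Let $m\in\{1,n\}$ and $y_1,\dots,y_r\in\mathcal A(\mathcal O_K)$. If the evaluation map $u:E_m\to\bigoplus_i y_i^*\mathcal L^m$ is generically surjective, then*
$$\sum_w\nu_w\,\iota_w(u)\le r\big(m\max_i\hat h(y_i)+C(h+\log m)\big).$$
*In particular $\sum_w\nu_w\beta_w(y)\le\hat h(y)+Ch$.*

(b) $\sum_w\nu_w\kappa_w\le Ch$.

*Proof.* Fix $\sigma$ and $x\in A_\sigma(\mathbb C)$. Pull $\mathcal L^m_\sigma$ back along $z\mapsto x+\exp z$. The pull-back has a holomorphic frame of norm $e^{-\pi m|z|^2/2}$, where $|z|$ is given by the Riemann form of $L$. The open ball of radius $\varrho_\sigma=\min(m^{-1/2},\rho_\sigma/2)$ injects into $A_\sigma$, and $A_\sigma$ has volume $\deg A/g!$. Cauchy's estimates on this ball give, for every section $F$,
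$$\|F(x)\|+\varrho_\sigma\|\nabla F(x)\|\le C\varrho_\sigma^{-g}(\deg A)^{1/2}\|F\|_{L^2}.\tag{5}$$
Here $\nabla$ is the Chern connection. By the matrix lemma, $\operatorname{av}_\sigma\log\varrho_\sigma^{-1}\le C(h+\log m)$. Also $-\hat\mu(E_m)\le Ch$.

(a) The target has degree $m\sum\hat h(y_i)$. By (5), $\|u\|_\sigma\le Cr^{1/2}\varrho_\sigma^{-g}(\deg A)^{1/2}$. Since $r\le m^g\deg A$, the claim follows from (4).

(b) The target is an extension of $0^*\mathcal L$ by $0^*\mathcal L\otimes\Omega$, where $\Omega=\mathcal I/\mathcal I^2$. Metrise $\Omega$ by the Riemann form, and make the splitting given by $\nabla$ orthogonal. The target then has degree $\widehat{\deg}\,\Omega$. On $\det\Omega$, the $L^2$ norm defining $h_F$ is $C(\deg A)^{1/2}$ times this norm. Hence $\widehat{\deg}\,\Omega\le h_F(A)+\frac12\log\deg A+C$. Apply (4) and (5). ∎

## 4. The $p$-adic estimate

Keep the model of §3. Fix a prime $p$ and a place $w\mid p$, and let $O$ be the ring of integers of $K_w$. Assume that $O$ contains an element $\varpi$ with $\varpi^p=p$. No assumption is made on the reduction at $w$. For a vector $c$ over $O$, let $|c|$ be its maximum norm.

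We use the following fact twice.

**(D)** *Let $u:O^N\to O^r$ be linear. Suppose that $r'$ of the coordinates of $u$ are divisible by $p^a$ on a direct summand of corank at most $q$. Then every $r\times r$ minor of $u$ has absolute value at most $p^{-a(r'-q)}$.*

Indeed, the ideal of these minors does not depend on the basis. In a basis adapted to the summand, each term of a minor has at least $r'-q$ factors divisible by $p^a$.

### Norms on small discs

The completion of $\mathcal A_O$ along the zero section has coordinate ring $O[[t_1,\dots,t_g]]$. For $0<R<1$, the Gauss norm
$$\Big\|\sum c_\alpha t^\alpha\Big\|_R=\max_\alpha|c_\alpha|R^{|\alpha|}$$
is multiplicative and at most $1$.

Let $f$ be a section of a line bundle on $\mathcal A_O$, let $x\in\mathcal A(O)$, and let $\tau_x$ be translation by $x$. Expand $\tau_x^*f$ as a power series in a trivialisation. Write $\|f\|_x$ for its Gauss norm at radius $p^{-1/p}$. Units have norm $1$, so this does not depend on the trivialisation. For integers $a\ge1$ we have:

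* **(N1)** If $f$ vanishes to order at least $pa$ at $x$, then $\|f\|_x\le p^{-a}$.
* **(N2)** $\|[p]^*F\|_x\ge|F(px)|$.
* **(N3)** If $F$ vanishes to order at least $a$ at $px$, then $\|[p]^*F\|_x\le p^{-a}$.

The first two are immediate. For the third, $[p]$ multiplies invariant differentials by $p$, and these generate all differentials. So $d([p]^*t_i)\equiv0\pmod p$. Hence the coefficients of $[p]^*t_i$ in total degree less than $p$ are divisible by $p$, and $\|[p]^*t_i\|_{p^{-1/p}}\le1/p$. Now use $[p]\circ\tau_x=\tau_{px}\circ[p]$.

**Lemma 5.** *Put $Q=\binom{p+g}{g}$. For each $x\in\mathcal A(\mathcal O_K)$ there is a linear map $\psi_x:O^Q\to H^0(\mathcal A_O,\mathcal L^{p+1})$ such that*
$$\|\psi_x(c)\|_x\ge p^{-1}\exp\big(-2p\kappa_w-\beta_w((p+1)x)\big)\,|c|\qquad\text{for all }c\in O^Q.$$

*Proof.* Choose $\gamma\in O$ with $|\gamma|=e^{-\kappa_w}$. By Cramer's rule there are $\vartheta_0,\dots,\vartheta_g\in E_1\otimes O$ whose expansions at the origin are congruent to $\gamma,\gamma t_1,\dots,\gamma t_g$ modulo $(t)^2$.

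Take $R=|\gamma|p^{-1/p}$. At radius $R$, the remainders have norm at most $R^2<|\gamma|R$. So each remainder is strictly smaller than the corresponding leading term. Let $\Phi_c$ be the form of degree $p$ in $g+1$ variables with coefficient vector $c$. Then
$$\|\Phi_c(\vartheta)\|_{p^{-1/p}}\ge\|\Phi_c(\vartheta)\|_R=\|\gamma^p\Phi_c(1,t)\|_R\ge|\gamma|^pR^p|c|=p^{-1}|\gamma|^{2p}|c|.$$

Choose $\eta\in E_1\otimes O$ with $|\eta((p+1)x)|=e^{-\beta_w((p+1)x)}$, and set
$$\psi_x(c)=\tau_{-x}^*\Phi_c(\vartheta)\otimes\tau_{px}^*\eta.$$
By the theorem of the cube and $\operatorname{Pic}O=0$, the map $y\mapsto\tau_y^*\mathcal L\otimes\mathcal L^{-1}$ is a homomorphism $\mathcal A(O)\to\operatorname{Pic}\mathcal A_O$. Hence $\tau_{-x}^*\mathcal L^p\otimes\tau_{px}^*\mathcal L\cong\mathcal L^{p+1}$ on $\mathcal A_O$. The bound follows from multiplicativity of the norm. ∎

**Proposition 6.** *Let $Z\subset A$ be defined over $K$ and equidimensional, of dimension $d\ge1$ and codimension $k\ge1$. Let $s\ge1$ be an integer. Let $\Sigma\subset\mathcal A(\mathcal O_K)$ be a finite set of points of $Z$, each satisfying*
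$$2p\kappa_w+\beta_w((p+1)x)\le s\log p.\tag{6}$$
*Then $E_n\otimes O$ has a direct summand $E'$ of corank at most $Cs^{g+k}p^dn^d\deg Z$ such that $|F(px)|\le p^{-s}$ for all $F\in E'$ and $x\in\Sigma$.*

*Proof.* Consider sequences $(x_1,F_1),\dots,(x_m,F_m)$, with $x_i\in\Sigma$ and $F_i\in E_n\otimes O$, such that
$$F_i\text{ vanishes to order at least }6s\text{ at }px_1,\dots,px_{i-1},\qquad|F_i(px_i)|>p^{-s}.$$
The $x_i$ are necessarily distinct, so there is such a sequence of maximal length $m$.

Let $E'$ consist of the sections vanishing to order at least $6s$ at $px_1,\dots,px_m$. It is a direct summand of corank at most $m(6s)^g$. By maximality, $|F(px)|\le p^{-s}$ for all $F\in E'$ and $x\in\Sigma$. It remains to prove
$$m\le Cs^kp^dn^d\deg Z.\tag{7}$$
We may assume $m\ge1$.

*A nearly triangular matrix.* For $c\in O^Q$ put $f_i(c)=\psi_{x_i}(c)\otimes[p]^*F_i$. These are sections of the single line bundle $\mathcal L^{p+1}\otimes[p]^*\mathcal L^n$. Its generic fibre is $L^{p+1+p^2n}$, and $p+1+p^2n\le2p^2n$. By Lemma 5, (6), (N2) and (N3),
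$$\|f_i(c)\|_{x_i}>p^{-3s}|c|\quad(c\ne0),\qquad\|f_i(c)\|_{x_l}\le p^{-6s}\quad(l<i).\tag{8}$$

Fix a trivialisation at each $x_l$. The norm $\|f\|_{x_l}$ is the maximum of the absolute values of the $O$-valued linear forms
$$\ell_{l,\alpha}(f)=\varpi^{|\alpha|}\cdot(\text{coefficient of }t^\alpha\text{ in }\tau_{x_l}^*f).$$
By (8), the forms $\ell_{i,\alpha}\circ f_i$ generate a submodule of $(O^Q)^\vee$ of full rank whose elementary divisors all have absolute value greater than $p^{-3s}$. So for each $i$ we can select $Q$ indices $\alpha$ for which these forms have determinant of absolute value greater than $p^{-3sQ}$.

Apply the $mQ$ selected forms to
$$f(\mathbf c)=\sum_if_i(c_i),\qquad\mathbf c=(c_1,\dots,c_m)\in O^{mQ}.$$
This defines a square matrix $M$ over $O$ with $m\times m$ blocks. The block $(l,i)$ records the forms at $x_l$ applied to $f_i$. Let $M_0$ be obtained from $M$ by replacing the blocks with $l<i$ by zero. Then $M_0$ is block triangular, and
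$$M_0\equiv M\pmod{p^{6s}},\qquad|\det M_0|>p^{-3smQ}.\tag{9}$$

*An upper bound for the determinant.* The vectors $\mathbf c$ for which $f(\mathbf c)$ vanishes to order at least $6ps$ along $Z$ form a direct summand of $O^{mQ}$. Lemma 2(a) is unaffected by extension of scalars, so the corank of this summand is at most
$$q=(d+1)(6ps)^k(2p^2n)^d\deg Z.$$
By (N1), $M$ is divisible by $p^{6s}$ on this summand. Hence so is $M_0$, and (D) gives $|\det M_0|\le p^{-6s(mQ-q)}$.

Comparison with (9) yields $mQ<2q$. Since $Q\ge p^g/g!$ and $k+2d-g=d$, this proves (7). ∎

## 5. Small points on an isolated subvariety

Note that if $Z\not\subset\langle Z(1/N)\rangle_N$, then the same holds for every larger $N$.

**Proposition 7.** *Let $Z\subset A$ be $\delta$-isolated, of dimension $d\ge1$ and codimension $k\ge1$. Assume that $\operatorname{Stab}Z$ is finite and acts transitively on the components of $Z$. Then $Z\not\subset\langle Z(1/N)\rangle_N$ for some*
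$$N\le C\delta\,\Lambda(\delta)^{2g+4k(k+1)}.$$

*Proof.* Write $\Lambda=\Lambda(\delta)$. Let $C_1,C_2\ge1$ be large constants depending only on $g$, and set
$$s=\lceil C_1\Lambda\rceil,\qquad P=\lceil C_2s^{(g+k)/d}\rceil,\qquad n=6g(2P)^{2g-2}\delta,\qquad N=4P^2n.$$
Since
$$\frac{2g(g+k)}d=2g+4k+\frac{4k^2}d\le2g+4k(k+1),$$
$N$ has the required size. In the rest of the proof, the constants $C$ do not depend on $C_1$ or $C_2$. Suppose, for a contradiction, that $Z\subset\langle Z(1/N)\rangle_N$.

*Step 1: admissible primes.* Let $\mathcal P$ be the set of primes in $(P,2P]$ that do not divide $|\operatorname{Stab}Z|$. By Lemma 3(a), $\log|\operatorname{Stab}Z|\le C\Lambda$. For $C_2$ large this is at most $P/4$, and the prime number theorem gives $\sum_{P<p\le2P}\log p\ge P/2$. Therefore
$$\sum_{p\in\mathcal P}\frac{\log p}p\ge\frac18.\tag{10}$$

*Step 2: interpolation points.* Let $p\in\mathcal P$. For $0\ne\xi\in A[p]$, the sets $Z$ and $Z+\xi$ have no common component, since transitivity would otherwise give $\xi\in\operatorname{Stab}Z$. So $[p]$ is generically injective on $Z$, and $\deg[p]Z=p^{2d}\deg Z$. By Lemmas 3(b) and 2(b), the restriction of $H^0(A,L^n)$ to $[p]Z$ has rank
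$$r_p\ge\frac{p^{2d}n^d\deg Z}{2^dd!}.\tag{11}$$

Suppose $F\in H^0(A,L^n)$ vanishes on $[p](Z(1/N))$. Then $[p]^*F$ vanishes on $Z(1/N)$. As $p^2n\le N$, our assumption shows that it vanishes on $Z$, so $F$ vanishes on $[p]Z$. Consequently there are $r_p$ points $x_{p,i}\in Z(1/N)$ such that evaluation of $H^0(A,L^n)$ at the points $px_{p,i}$ is surjective.

Choose one model as in §3, for the integer $n$ and all the points $x_{p,i}$ with $p\in\mathcal P$. Take $K$ to contain a field of definition of $Z$ and the numbers $p^{1/p}$ for $p\in\mathcal P$.

*Step 3: choice of the prime.* By Lemma 4(b) and (10), some $p\in\mathcal P$ satisfies
$$\sum_{w\mid p}\nu_w\kappa_w\le C\Lambda\,\frac{\log p}p.$$
Fix this $p$, and write $r=r_p$ and $x_i=x_{p,i}$. We have $\hat h((p+1)x_i)\le(p+1)^2/N\le1$. So Lemma 4(a) gives, for each $i$,
$$\sum_{w\mid p}\nu_w\big(2p\kappa_w+\beta_w((p+1)x_i)\big)\le C\Lambda\log p\le\tfrac12s\log p,$$
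provided $C_1$ is large. All terms are nonnegative. Hence the places $w\mid p$ at which $x_i$ satisfies (6) have total weight at least $1/2$.

Let $\Sigma_w$ be the set of those $x_i$ that satisfy (6) at $w$. Summing over $i$ gives
$$\sum_{w\mid p}\nu_w|\Sigma_w|\ge r/2.\tag{12}$$

*Step 4: the contradiction.* Let $u:E_n\to\bigoplus_i(px_i)^*\mathcal L^n$ be the evaluation map. For each $w\mid p$, apply Proposition 6 to $\Sigma_w$. By (11), the resulting corank is at most $Cs^{g+k}p^{-d}r$. This is at most $r/4$ for $C_2$ large. By (D),
$$\iota_w(u)\ge(|\Sigma_w|-r/4)\,s\log p\qquad(w\mid p).$$
At the other places $\iota_w(u)\ge0$. With (12), this gives
$$\sum_w\nu_w\,\iota_w(u)\ge\tfrac14rs\log p.$$

On the other hand, $n\hat h(px_i)\le np^2/N\le1$ and $\log n\le\Lambda+C\log p$. So Lemma 4(a) gives
$$\sum_w\nu_w\,\iota_w(u)\le Cr\Lambda\log p.$$
Thus $s\le C\Lambda$, which is false for $C_1$ large. ∎

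**Proposition 8.** *There is a constant $C_3=C_3(g)\ge1$ with the following property. Let $Z\subset A$ be irreducible, $\delta$-isolated, of codimension $k$, and not a coset. Then $Z\not\subset\langle Z(1/N)\rangle_N$ for every integer $N\ge C_3\,\delta\,\Lambda(\delta)^{2g+4k(k+1)}$.*

*Proof.* Let $B$ be the identity component of $\operatorname{Stab}Z$. Put $A'=B^\perp$ and $Z'=Z\cap A'$, and let $\varphi:B\times A'\to A$ be addition. Then $\varphi^{-1}(Z)=B\times Z'$.

We check the hypotheses of Proposition 7 for $Z'$ in $(A',L|_{A'})$.

* $Z'$ is equidimensional of codimension $k$ in $A'$. Its dimension $\dim Z-\dim B$ is positive because $Z$ is not a coset.
* Its stabilizer $A'\cap\operatorname{Stab}Z$ is finite. It contains $A'\cap B\cong\ker\varphi$, which permutes the components of $Z'$ transitively.
* The set $W=\langle Z\rangle_\delta$ is $B$-invariant, so $\varphi^{-1}(W)=B\times(W\cap A')$. As $\varphi$ is finite étale, the components of $Z'$ are components of $W\cap A'$. Restricting divisors to $A'$ shows that $Z'$ is $\delta$-isolated in $A'$.

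By Lemma 3(a), $\deg B\le\delta^g\deg A$. By (3), the quantity $\Lambda(\delta)$ for $A'$ is therefore at most $C$ times the one for $A$. So if $C_3$ is large enough, Proposition 7 gives an $N$-divisor $D'$ on $A'$ that contains $Z'(1/N)$ and misses a point $z\in Z'$.

Choose an $N$-divisor $D_B$ on $B$ missing $0$, taking $D_B=0$ if $B=0$. The divisor $D_B\times A'+B\times D'$ has class $N\varphi^*L$ and misses $(0,z)$. It contains $\varphi^{-1}(Z(1/N))$, because $\hat h(a)\le\hat h(b+a)$ for $(b,a)\in B\times A'$. By Lemma 1, $z\notin\langle Z(1/N)\rangle_N$. ∎

## 6. Proofs of the main results

**Proposition 9.** *Let $V\subset A$ be irreducible of codimension $k$. Assume that $\langle V\rangle_\delta\ne A$, and that no coset lies between $V$ and $\langle V\rangle_\delta$. Then $V\not\subset\langle V(1/\theta)\rangle_\theta$ for some $\theta\le C\delta\Lambda(\delta)^{\lambda(g,k)}$. In particular $\mu(V)\ge1/\theta$.*

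*Proof.* Define
$$\delta_1=\delta,\qquad\delta_{j+1}=\big\lceil C_3\,\delta_j\,\Lambda(\delta_j)^{2g+4j(j+1)}\big\rceil,\qquad\theta=\delta_{k+1}.$$
By induction, $\Lambda(\delta_j)\le C\Lambda(\delta)$ for $j\le k+1$. Since $\sum_{j=1}^k(2g+4j(j+1))=\lambda(g,k)$, the integer $\theta$ has the required size.

Suppose $V\subset\langle V(1/\theta)\rangle_\theta$, and put $W_j=\langle V\rangle_{\delta_j}$. The sets $W_j$ decrease, and our supposition gives
$$W_j=\langle V(1/\delta_j)\rangle_{\delta_j}\qquad(j\le k+1).$$
We show by induction that every component of $W_j$ containing $V$ has codimension at least $j$. For $j=k+1$ this is absurd.

The case $j=1$ is the hypothesis $W_1\neq A$. Assume the claim for some $j\le k$. Suppose that $Z\supset V$ is a component of $W_{j+1}$ of codimension at most $j$. Then $Z$ lies in a component of $W_j$ containing $V$, which has codimension at least $j$. So $Z$ is itself a component of $W_j$, of codimension exactly $j$.

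As $\langle Z\rangle_{\delta_j}=W_j$, the variety $Z$ is $\delta_j$-isolated. It is not a coset, because $V\subset Z\subset W_1$. But
$$Z\subset W_{j+1}\subset\langle Z(1/\delta_{j+1})\rangle_{\delta_{j+1}},$$
which contradicts Proposition 8. ∎

**Proof of Theorem A.** Let $Z\supset V$, of codimension $j$, realise $\omega=\omega(V)$. Put $\delta=\lfloor(g+1)!\,\omega\rfloor+1$. As in the proof of Lemma 2(a),
$$h^0(Z,L^\delta)\le(g+1)\delta^{g-j}\omega^j\deg A<\frac{\delta^g\deg A}{g!}=h^0(A,L^\delta).$$
So $\langle V\rangle_\delta\ne A$. Since $V$ is transverse, Proposition 9 applies and gives
$$\mu(V)\ge\frac1{C\max(1,\omega)\,\Lambda(\omega)^{\lambda(g,k)}}.\tag{13}$$
This proves the theorem when $\omega\ge1$.

If $\omega<1$, choose an integer $\ell$ with $1\le\ell^2\omega\le4$. A component $V_\ell$ of $[\ell]^{-1}V$ is transverse, and $\omega(V_\ell)\le4$ by (2). Applying (13) to $V_\ell$ gives
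$$\mu(V)=\ell^2\mu(V_\ell)\ge\frac{\ell^2}{C\Lambda(4)^{\lambda(g,k)}}\ge\frac1{C\,\omega\,\Lambda(\omega)^{\lambda(g,k)}}.\qquad∎$$

**Proof of Corollary B.** We may take $a\in B^\perp$. Then $\hat h(x)\ge\hat h(x-a)$ for $x\in V$, so $\mu(V)\ge\mu(V-a)$. The variety $V-a$ is transverse in $B$, and its index $\omega$ in $B$ is at most $(\deg V/\deg B)^{1/k}$. Apply Theorem A to $(B,L|_B)$, and bound $h_F(B)$ by (3). ∎

**Proof of Theorem C.** We prove the following by induction on $\dim V$. For every irreducible $V\subset A$, the set $V\cap X(1/\theta)$ is covered by at most $\theta^{\dim V}\deg V$ cosets contained in $X$. The theorem is the case $V=A$.

The claim is clear if $V$ is a point, or if $V$ lies in a coset contained in $X$. In every other case, some $\theta$-divisor $D$ contains $V\cap X(1/\theta)$ but not $V$. If $V\not\subset X$, this follows from $\theta\ge\delta$. If $V\subset X$, then $\langle V\rangle_\delta\subset X$, and it follows from Proposition 9.

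The components of $V\cap D$ have dimension $\dim V-1$ and total degree at most $\theta\deg V$. Apply the induction hypothesis to each of them. ∎

## References

* [AD] F. Amoroso, S. David, *Minoration de la hauteur normalisée dans un tore*, J. Inst. Math. Jussieu 2 (2003).
* [AV] F. Amoroso, E. Viada, *Small points on subvarieties of a torus*, Duke Math. J. 150 (2009).
* [Bo1] J.-B. Bost, *Intrinsic heights of stable varieties and abelian varieties*, Duke Math. J. 82 (1996).
* [Bo2] J.-B. Bost, *Périodes et isogénies des variétés abéliennes sur les corps de nombres*, Séminaire Bourbaki 795, Astérisque 237 (1996).
* [CP] M. Chardin, P. Philippon, *Régularité et interpolation*, J. Algebraic Geom. 8 (1999).
* [CVV] S. Checcoli, F. Veneziano, E. Viada, *A sharp Bogomolov-type bound*, New York J. Math. 18 (2012); arXiv:1605.05198.
* [DP1] S. David, P. Philippon, *Minorations des hauteurs normalisées des sous-variétés de variétés abéliennes II*, Comment. Math. Helv. 77 (2002).
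* [DP2] S. David, P. Philippon, *Minorations des hauteurs normalisées des sous-variétés des puissances des courbes elliptiques*, Int. Math. Res. Papers (2007).
* [Ga1] A. Galateau, *Une minoration du minimum essentiel sur les variétés abéliennes*, Comment. Math. Helv. 85 (2010); arXiv:0807.0171.
* [Ga2] A. Galateau, *Le problème de Bogomolov effectif sur les variétés abéliennes*, Algebra Number Theory 4 (2010).
* [GGK] Z. Gao, T. Ge, L. Kühne, *The uniform Mordell–Lang conjecture*, Publ. Math. IHÉS 143 (2026).
* [GR] É. Gaudron, G. Rémond, *Théorème des périodes et degrés minimaux d'isogénies*, Comment. Math. Helv. 89 (2014); arXiv:1105.1230.
* [La] R. Lazarsfeld, *Positivity in Algebraic Geometry II*, Springer, 2004.
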